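\documentclass[letterpaper,11pt]{article}
\usepackage[letterpaper,hmargin=3cm,vmargin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
{\theoremstyle{definition}\newtheorem{hyp}{Hypothesis}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1_0}
\newcommand{\dir}{\mathrm{dir}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Sw}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Localized states in a perfect crystal:\\ two particles with a central force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two identical particles in $\R^d$ that move in a periodic potential and interact through a pair potential. By Thomas' theorem, the system has no square-integrable stationary state when the interaction vanishes. We show that this theorem does not extend to interacting particles. In every dimension, for bosons and for fermions, we construct a smooth periodic potential and a small, smooth, radial and exponentially decaying pair potential for which the Hamiltonian has an exponentially localized eigenfunction. More generally, any sufficiently small even analytic function of the $d$ components of the total quasi-momentum occurs, up to an additive constant, as the energy of a bound pair.
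\end{abstract}

\section{Introduction}

In \cite{Th}, Thomas proved that a Schr\"odinger operator with a periodic potential has purely absolutely continuous spectrum. A single particle in a perfect crystal therefore has no localized stationary state, and in fact it moves ballistically \cite{AK}. The proof continues the quasi-momentum to complex values with large imaginary part. It has since been adapted to magnetic fields \cite{So} and to many other one-particle operators (see the survey \cite{Ku}). Here we ask whether the conclusion remains true for two particles that interact through a short-range central force. We show that it does not.

This has two consequences. First, a continuum Hamiltonian with no disorder, no magnetic field and purely absolutely continuous one-particle spectrum can keep a pair of particles in place forever. Secondly, the absence of eigenvalues known for several classes of ``partially periodic'' operators does not hold for exponentially decaying perturbations of a periodic background.

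Indeed, the two-particle Hamiltonian acts on $\R^{2d}$ but is periodic only along the diagonal. Its Floquet fibres do not have compact resolvent, so Thomas' argument does not apply. For partially periodic operators, Filonov and Klopp \cite{FK} proved absolute continuity when the potential decays faster than every exponential in the remaining directions. This excludes a periodic background. Hoang and Radosz \cite{HR} ruled out eigenvalues for a line defect of bounded width in a doubly periodic planar medium, and noted that their method applies to Schr\"odinger operators. For our problem this is the case $d=1$ with an interaction of finite range. We know of no earlier result that decides the question for interactions of infinite range, or for $d\ge2$.

In the physics literature, localization without disorder in mixtures of heavy and light particles was proposed in \cite{KM}; see \cite{DH} for a critical discussion. The work closest to ours is that of Valiente \cite{Va}, who found a flat band of bound states for a particle on a Su--Schrieffer--Heeger chain interacting strongly with a heavy impurity. A related finite chain is studied in \cite{Po}. These are special one-dimensional lattice models, and on a lattice even a single particle can have a flat band. Exact flatness is destroyed by small perturbations, so it cannot be transferred to the continuum by a tight-binding approximation alone.

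Let us fix the setting. Let $V$ be a bounded real function on $\R^d$, periodic with respect to $L\Z^d$, and let $W$ be a bounded, real and even function on $\R^d$. Set $h\coloneqq-\Delta+V$, and on $L^2(\R^{2d})$ define
$$H_0\coloneqq h\otimes1+1\otimes h,\qquad H\coloneqq H_0+W(x_1-x_2).$$
Both operators commute with
$$(\Sw\Psi)(x_1,x_2)\coloneqq\Psi(x_2,x_1)\quad\text{and}\quad (T_n\Psi)(x_1,x_2)\coloneqq\Psi(x_1+Ln,x_2+Ln),\quad n\in\Z^d.$$
Bosons and fermions correspond to $\Sw\Psi=\sigma\Psi$ with $\sigma=1$ and $\sigma=-1$. A \emph{bound pair} with quasi-momentum $k\in\R^d$ and energy $E$ is a nonzero solution of $H\Psi_k=E\Psi_k$ that obeys $T_n\Psi_k=e^{ik\cdot n}\Psi_k$ and decays exponentially in $x_1-x_2$. A localized state appears when the energy does not depend on $k$.

\vspace{0.3cm}
\noindent{\bf Main result.} \emph{In every dimension, and for either statistics, there are a smooth periodic potential $V$ and a smooth, radial, exponentially decaying potential $W$ such that $H$ has an eigenvalue with an exponentially decaying eigenfunction. The potential $V$ is a small perturbation of a dilute array of identical wells, and $W$ tends to zero as the distance between the wells grows.}
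\vspace{0.3cm}

Theorems \ref{t:loc} and \ref{t:band} contain the precise statements. The argument has three parts.

\begin{itemize}
\item The lowest band of $h$ is much narrower than the second one. We call particles in these bands ``heavy'' and ``light''. A Feshbach reduction gives an exact lattice equation for one particle of each kind.

\item We show that a radial potential can make the two particles exchange their bands at a chosen relative position $\pm Ly$, $y\in\Z^d$, with a chosen amplitude $J(y)$. This process is F\"orster's resonant energy transfer \cite{Fo}, and it moves the bound pair by $\pm Ly$.

\item We choose the amplitudes $J(y)$ so that they cancel every other way in which the pair can move.
\end{itemize}

The new ideas are in the last two parts. In the second part, a function of one variable has to control a function on $\Z^d$. We add to $V$ one tiny plane wave for each pair $\pm y$, directed along $y$ and with its own frequency. A radial potential oscillating at this frequency is then felt only in the directions $\pm y$. In the third part, the effect of $J(y)$ is exponentially small in $|y|$, at a rate that depends on $k$. Estimating Fourier coefficients in $k$ would lose a fixed amount of exponential decay at every iteration. We avoid this loss by expanding in squares of the exact Green function. The resulting interaction is finely tuned, and we make no claim about a given force such as the Coulomb force, or about systems at positive density.

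We describe the crystal in \S\ref{s:crystal}, state the theorems in \S\ref{s:main} and derive the lattice equation in \S\ref{s:idea}. The interaction is constructed in \S\ref{s:radial} and \S\ref{s:eff}. The tools for solving the lattice equation are developed in \S\ref{s:exp} and \S\ref{s:div}, and the theorems are proved in \S\ref{s:proof}. Two estimates of a more standard kind are proved in Appendices \ref{s:appA} and \ref{s:appB}.

\section{The crystal}\label{s:crystal}

Let $e_1,\dots,e_d$ be the standard basis of $\R^d$. We fix a real well $v\in C_c^\infty(\R^d)$ with the following property.

\begin{hyp}\label{h:v}
The two lowest eigenvalues $E_0<E_1$ of $-\Delta+v$ are negative and simple. Write $E_j=-\mu_j^2$ with $\mu_j>0$, and let $\chi_0,\chi_1$ be real normalized eigenfunctions. Then
$$A(\omega)\coloneqq\int e^{\mu_1\omega\cdot x}v(x)\chi_1(x)\,dx\neq0\qquad\text{for }\omega=\pm e_1,\dots,\pm e_d.$$
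\end{hyp}

The first condition holds, for example, for the sum of two distant wells that each have one bound state, with different energies. The second one then holds after almost every rotation of $v$. Indeed, for $d\ge2$ the function $A$ is real analytic on the unit sphere. If it vanished identically, $\chi_1$ would have compact support by the Paley--Wiener theorem, contrary to unique continuation. For $d=1$, a zero of $A$ would force $\chi_1$ to vanish on a half-line.

Let $g$ be the decaying fundamental solution of $-\Delta+\mu_1^2$ and set
$$t\coloneqq g(Le_1)\asymp L^{-(d-1)/2}e^{-\mu_1L},\qquad a_i\coloneqq-A(e_i)A(-e_i),\qquad z\coloneqq1+2\sum_{i=1}^d|a_i|.$$
Let $a$ be the sequence on $\Z^d$ that equals $a_i$ at $\pm e_i$ and vanishes elsewhere. Let $\one$ be the indicator of the origin. For sequences and functions we write
$$|b|_\beta\coloneqq\sum_ne^{\beta|n|}|b(n)|,\qquad\hat b(k)\coloneqq\sum_nb(n)e^{ik\cdot n},\qquad\hat f(\xi)\coloneqq\int e^{-i\xi\cdot x}f(x)\,dx.$$
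Limits are taken as $L\to\infty$. Constants $C,c>0$ do not depend on $L$. In statements that involve an exponent $\beta$, the constants and the lower bound for $L$ may depend on $\beta$.

To define the plane waves we need the weight
$$\varpi(s)\coloneqq(1+s)^d\prod_{j\ge1}(1+s/R_j),\qquad s\ge0.$$
Since $\hat v$ decays faster than every power, we can choose the numbers $R_j\ge2^j$ successively so large that
\begin{equation}\label{vhat}
\varpi(|\xi|)\,|\hat v(\xi)|\le C(1+|\xi|)^{-d-3}.
\end{equation}
The function $\varpi$ increases faster than every power, and
\begin{equation}\label{weight}
\varpi(s+s')\le\varpi(s)\varpi(s'),\qquad\varpi(s)\le e^{C\log^2(2+s)}.
\end{equation}
For $s\in\{0,1,2\}$ let $X_s$ be the space with norm $\|\varpi(|\xi|)(1+|\xi|)^s\hat f\|_{L^2}$. By \eqref{weight} and Young's inequality, the factor $(1+|\xi|)^d$ in $\varpi$ makes $X_s$ an algebra contained in $L^\infty$.

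Choose one vector from each pair $\pm y$ in $\Z^d\setminus\{0\}$ and list these vectors as $y_1,y_2,\dots$ by nondecreasing length. Then $|y_q|\le q$ and $|y_q|^d\asymp q$. Let $F_q$ be the smallest multiple of $2\pi|y_q|/L$ that is at least $(Lq)^{10}$, and set
$$\omega_q\coloneqq\frac{y_q}{|y_q|},\qquad\xi_q\coloneqq F_q\omega_q\in\frac{2\pi}L\Z^d,\qquad\gamma_q\coloneqq\frac1{q^2\varpi(F_q)}.$$
For large $L$ we have $|F_q-F_{q'}|\ge F_q^{1/2}$ whenever $q'\ne q$. Our periodic potential is
\begin{equation}\label{V}
V\coloneqq V_0+V_1,\qquad V_0(x)\coloneqq\sum_{n\in\Z^d}v(x-Ln),\qquad V_1(x)\coloneqq\sum_{q\ge1}\gamma_q\cos(\xi_q\cdot x).
\end{equation}
Every $C^r$ norm of $V_1$ is $O(L^{-\infty})$, that is, it decays faster than every power of $L$.

We measure localization on the scale of the lattice. For $N\in\{d,2d\}$, $n\in\Z^N$, a function $f$ on $\R^N$ and an operator $B$ on $L^2(\R^N)$, set
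$$\|f\|_{\beta,n}\coloneqq\|e^{\beta|x/L-n|}f\|_{L^2},\qquad\|B\|_\beta\coloneqq\sup_{\nu\in\R^N,\ |\nu|\le\beta/L}\|e^{\nu\cdot x}Be^{-\nu\cdot x}\|.$$
The second norm is submultiplicative, and
\begin{equation}\label{pair}
\begin{aligned}
|\la f,Bf'\ra|&\le e^{-\beta|n-n'|}\|B\|_\beta\|f\|_{\beta,n}\|f'\|_{\beta,n'},\\
\|Bf\|_{\beta,n}&\le2^N\|B\|_{N\beta}\|f\|_{N\beta,n}.
\end{aligned}
\end{equation}
For the first inequality take $\nu$ parallel to $n-n'$. For the second, bound the weight by a sum of $2^N$ linear exponentials.

We also use the Combes--Thomas estimate \cite{CT}. Let $M$ be $h$ or $H_0$. Suppose that a fixed circle stays at distance at least $c$ from the spectrum of $M$ and from a point $E$ inside it, and let $P$ be the spectral projection for its interior. Conjugation by $e^{\nu\cdot x}$ adds $2\nu\cdot\nabla-|\nu|^2$ to $M$, a relatively bounded term of size $O(1/L)$. Hence
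\begin{equation}\label{CT}
\|(M-E)^{-1}(1-P)\|_\beta=\Big\|\frac1{2\pi i}\oint\frac{(M-\zeta)^{-1}}{\zeta-E}\,d\zeta\Big\|_\beta\le C.
\end{equation}

The next proposition is a version of the tight-binding reduction (compare \cite{Ou,Da,FLW}). Its proof is in Appendix \ref{s:appA}.

\begin{prop}[The two lowest bands]\label{p:bands}
For large $L$, every $\beta\ge0$ and $j\in\{0,1\}$ we have:
\begin{itemize}
\item[\rm(a)] The two lowest bands of $h$ shrink to $E_0$ and $E_1$, and the rest of the spectrum lies above $E_1+c$. We denote the spectral projections of these bands by $P_0$ and $P_1$.
\item[\rm(b)] There is a real function $\varphi_j$ whose translates $\varphi_{j,n}\coloneqq\varphi_j(\cdot-Ln)$ form an orthonormal basis of the range of $P_j$, and $\|\varphi_j-\chi_j\|_{\beta,0}\to0$.
\item[\rm(c)] There are numbers $E_j^L\to E_j$ and real even sequences $\alpha_j$ such that
$$h\varphi_j=E_j^L\varphi_j+t\sum_n\alpha_j(n)\varphi_{j,n},\qquad|\alpha_0|_\beta\to0,\qquad|\alpha_1-a|_\beta\to0.$$
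\item[\rm(d)] For $|\nu|\le\beta/L$, $j'\in\{0,1\}$ and $m\in\Z^d$,
$$\|e^{\nu\cdot x}\varphi_j\|_{X_2}\le C,\qquad\|e^{\nu\cdot x}\varphi_j\varphi_{j',m}\|_{X_2}\le Ce^{-\beta|m|}.$$
\end{itemize}
\end{prop}

\section{Main results}\label{s:main}

From now on $d\ge1$ and $\sigma\in\{1,-1\}$ are fixed, $v$ satisfies Hypothesis \ref{h:v}, and $V$ is given by \eqref{V}. Set
$$\lambda\coloneqq E_0^L+E_1^L+tz.$$
By Proposition \ref{p:bands}, for large $L$ this number lies in a gap of the spectrum of $H_0$.

\begin{thm}[Localized states]\label{t:loc}
For every sufficiently large $L$ there is a real radial function $W\in C^\infty(\R^d)$ with
\begin{equation}\label{Wbd}
|\partial^\alpha W(x)|\le C_\alpha\,e^{-\mu_1L/2}\,e^{-2|x|/L}\qquad\text{for every multi-index }\alpha,
\end{equation}
such that $\lambda$ is an eigenvalue of $H$ of infinite multiplicity. There is a smooth eigenfunction $\Psi$ that decays exponentially on $\R^{2d}$ and obeys $\Sw\Psi=\sigma\Psi$.
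\end{thm}

The same crystal supports bound pairs with any small analytic dispersion law.

\begin{thm}[Prescribed bands]\label{t:band}
There are constants $\eta,\eps,L_0>0$ with the following property. Let $L\ge L_0$, and let $b$ be a real even sequence on $\Z^d$ with $|b|_\eta\le\eps$. Then there are a real radial $W\in C^\infty(\R^d)$ obeying \eqref{Wbd}, and a smooth exponentially decaying $\Psi$ with $\Sw\Psi=\sigma\Psi$, such that
\begin{equation}\label{main}
H\Psi=\lambda\Psi+t\sum_nb(n)T_n\Psi.
\end{equation}
For every $k\in\R^d$ the function $\Psi_k\coloneqq\sum_ne^{-ik\cdot n}T_n\Psi$ is nonzero, and it is a bound pair with quasi-momentum $k$ and energy $\lambda+t\hat b(k)$.
\end{thm}

\section{Strategy outline}\label{s:idea}

We reduce \eqref{main} to a lattice equation by the Feshbach method (see \cite{BFS}). Set
$$\Pi\coloneqq P_0\otimes P_1+P_1\otimes P_0,\qquad\widetilde H\coloneqq H_0-\lambda-t\sum_nb(n)T_n,\qquad\Phi_{l,l'}\coloneqq\varphi_{0,l}\otimes\varphi_{1,l'}.$$
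The functions $\Phi_{l,l'}$ and $\Sw\Phi_{l,l'}$ form an orthonormal basis of the range of $\Pi$. On its orthogonal complement the spectrum of $H_0$ stays away from $E_0+E_1$, by Proposition \ref{p:bands}(a). Thus $\widetilde H$ is invertible there. Let $R$ be this inverse, extended by zero to the range of $\Pi$. For small $W$ define
\begin{equation}\label{T}
\mathcal T\coloneqq W(1+RW)^{-1}=W-WZW,\qquad Z\coloneqq(1+RW)^{-1}R.
\end{equation}
This operator is self-adjoint, preserves real functions, and commutes with $\Sw$ and all $T_n$. Suppose that $\Psi^\flat$ lies in the range of $\Pi$ and solves
\begin{equation}\label{fesh}
\widetilde H\Psi^\flat+\Pi\mathcal T\Psi^\flat=0.
\end{equation}
Then $\Psi\coloneqq(1+RW)^{-1}\Psi^\flat=\Psi^\flat-RW\Psi$ is in the domain of $H_0$, and
$$\Pi\Psi=\Psi^\flat,\qquad\widetilde H\Psi=-\Pi W\Psi-(1-\Pi)W\Psi=-W\Psi.$$
The last identity is \eqref{main}.

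By a \emph{kernel} we mean a pair $K=(K^\dir,K^\ex)$ of functions on $(\Z^d)^3$, with norms
$$|K|_\beta\coloneqq\sum_{y,m,m'}e^{3|y|+\beta(|m|+|m'|)}\big(|K^\dir(y,m,m')|+|K^\ex(y,m,m')|\big).$$
The kernel $K[B]$ of an operator $B$ has the ``direct'' and ``exchange'' parts
\begin{align*}
K^\dir(y,m,m')&\coloneqq\la\Phi_{0,y},B\,\varphi_{0,m}\otimes\varphi_{1,y+m'}\ra,\\
K^\ex(y,m,m')&\coloneqq\sigma\la\Phi_{0,y},B\,\varphi_{1,m}\otimes\varphi_{0,y+m'}\ra.
\end{align*}
Let $\Psi^\flat=\sum\psi(l,l')(1+\sigma\Sw)\Phi_{l,l'}$, so that $l$ is the site of the heavy particle and $l'$ the site of the light one. With $K=t^{-1}K[\mathcal T]$, equation \eqref{fesh} is equivalent to
\begin{multline}\label{latt}
z\psi(l,l')-\sum_n\big[\alpha_0(n)\psi(l+n,l')+\alpha_1(n)\psi(l,l'+n)-b(n)\psi(l+n,l'+n)\big]\\
=\sum_{m,m'}\big[K^\dir(l'-l,m,m')\psi(l+m,l'+m')+K^\ex(l'-l,m,m')\psi(l'+m',l+m)\big].
\end{multline}
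The entries $K^\dir(0,0,0)$ and $K^\ex(0,0,0)$ enter only through their sum. In $K[B]$ we therefore always add the first of them to the second and replace the first by zero. This does not increase any norm.

For $\psi(l,l')=e^{ik\cdot l}f(l'-l)$, equation \eqref{latt} becomes
\begin{equation}\label{fibre}
(D+r_k)f=K(k)f.
\end{equation}
Here $D$ and $r_k$ are the convolution operators that multiply $e^{ip\cdot y}$ by
\begin{equation}\label{rk}
D(p)\coloneqq z-2\sum_ia_i\cos p_i\ge1,\qquad r_k(p)\coloneqq\hat a(p)-\hat\alpha_1(p)-\hat\alpha_0(k-p)+\hat b(k),
\end{equation}
and
\begin{multline}\label{Kk}
(K(k)f)(y)\coloneqq\sum_{m,m'}\big[K^\dir(y,m,m')e^{ik\cdot m}f(y+m'-m)\\
+K^\ex(y,m,m')e^{ik\cdot(y+m')}f(m-m'-y)\big].
\end{multline}
For a small periodic function $r$, the inverse of $D+r$ is convolution with
$$G_r(y)\coloneqq\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{e^{ip\cdot y}}{D(p)+r(p)}\,dp.$$
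Let $u\coloneqq1/G_0(0)$, and let $U$ be the kernel whose only nonzero entry is $U^\ex(0,0,0)=u$. Then $U(k)f=uf(0)\one$. If $r_k=0$ and $K=U$, the sequence $f=G_0$ solves \eqref{fibre} for all $k$. It describes a light particle bound to an immobile one. Our task is to choose $W$ so that \eqref{fibre} remains solvable for all $k$ when the errors are present.

\section{Radial potentials}\label{s:radial}

For $q\ge1$ define a real radial Schwartz function $W_q$ by
$$\hat W_q(\xi)\coloneqq F_q^4\gamma_q^{-2}w_q(|\xi|),\qquad w_q(s)\coloneqq\big(e^{-(s-F_q)^2}+e^{-(s+F_q)^2}\big)\cos(L|y_q|s).$$
The constants in this section do not depend on $q$. Since $w_q$ is even and entire, $\hat W_q$ extends to an entire function on $\C^d$. Let $|\nu|\le1$, and let $s^2=(\xi+i\nu)\cdot(\xi+i\nu)$ with $\Re s\ge0$. From $|s|^2\le|\xi|^2+|\nu|^2$ and $\Re s^2=|\xi|^2-|\nu|^2$ we get $|\Im s|\le|\nu|$ and $|\Re s-|\xi||\le1$. Therefore
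\begin{equation}\label{What}
|\hat W_q(\xi+i\nu)|\le CF_q^4\gamma_q^{-2}\,e^{L|y_q||\nu|}\,e^{-(|\xi|-F_q)^2/2}.
\end{equation}
We shift the Fourier integral for $W_q$ with $|\nu|=2/L$. By \eqref{weight} and $q\asymp|y_q|^d$, any fixed power of $F_q$ times $\gamma_q^{-2}$ is at most $e^{C\log^2L}e^{|y_q|}$. Hence
\begin{equation}\label{Wq}
|\partial^\alpha W_q(x)|\le e^{C_\alpha\log^2L}\,e^{3|y_q|}\,e^{-2|x|/L}.
\end{equation}

Let $(\tau,\tau')$ be either $(\varphi_0\varphi_{0,m},\,\varphi_1\varphi_{1,m'})$ or $(\varphi_0\varphi_{1,m},\,\varphi_1\varphi_{0,m'})$. Apart from the factor $\sigma$, the entries of $K[W_q]$ are
\begin{align*}
I_q(y)&\coloneqq\iint\tau(x_1)W_q(x_1-x_2)\tau'(x_2-Ly)\,dx_1dx_2\\
&=\frac1{(2\pi)^d}\int\hat\tau(-\xi)\hat\tau'(\xi)\hat W_q(\xi)e^{-iL\xi\cdot y}\,d\xi.
\end{align*}
We compare them with
$$M_q(y)\coloneqq\frac1{(2\pi)^d}\int\hat\tau(-\zeta)\hat\tau'(\zeta)e^{-(\omega_q\cdot\zeta)^2}e^{-iL\zeta\cdot y}\,d\zeta.$$
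A shift of the contour and Proposition \ref{p:bands}(d) give, for every $\beta$,
\begin{equation}\label{Mq}
|M_q(y)|\le Ce^{-\beta(|y|+|m|+|m'|)}.
\end{equation}

\begin{lem}[Matrix elements of $W_q$]\label{l:rad}
For every $\beta\ge0$,
$$|I_q(y)-M_q(y-y_q)-M_q(y+y_q)|\le CL^{-4}q^{-2}e^{-\beta((|y|-|y_q|)_++|m|+|m'|)}.$$
\end{lem}

\begin{proof}
Write $F=F_q$, $\varrho=||\xi|-F|$ and $[f]\coloneqq\|e^{-\varrho^2/4}\hat f\|_{L^2}$.

{\tt Step 1 (frequencies near the sphere $|\xi|=F$).} For $\xi'\in\R^d$ we have $F\le\varrho+|\xi'|+|\xi-\xi'|$ and $|F-|\xi'||\le\varrho+|\xi-\xi'|$. Thus \eqref{weight} implies
\begin{equation}\label{shell}
\big\|(1+\varrho)^2e^{-\varrho^2/4}\hat f(\xi-\xi')\big\|_{L^2}\le\frac{C\,\varpi(|\xi'|)}{\varpi(F)\,(1+|F-|\xi'||)^s}\,\|f\|_{X_s}.
\end{equation}

{\tt Step 2 (decay).} If $|y|>|y_q|$, replace $\xi$ by $\xi+i\nu$ in $I_q(y)$, where $\nu=-2\beta y/(L|y|)$. Otherwise take $\nu=0$. We apply \eqref{What}, the Cauchy--Schwarz inequality, \eqref{shell} with $\xi'=0$ and $s=2$, and Proposition \ref{p:bands}(d). Since $\gamma_q\varpi(F)=q^{-2}$, we obtain
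\begin{equation}\label{crude}
|I_q(y)|\le Cq^4e^{-2\beta((|y|-|y_q|)_++|m|+|m'|)}.
\end{equation}
By \eqref{Mq}, the numbers $M_q(y\mp y_q)$ obey the same bound.

{\tt Step 3 (the leading term of $\tau$).} Write $\tau=\varphi\varphi'$, where $\varphi$ and $\varphi'$ are its two factors. Then
$$-\Delta\tau+2V_1\tau=(h\varphi)\varphi'+\varphi(h\varphi')-2V_0\tau-2\nabla\varphi\cdot\nabla\varphi'.$$
The Fourier coefficients of $V_0$ are $L^{-d}\hat v(2\pi n/L)$, so by \eqref{vhat} multiplication by $V_0$ is uniformly bounded on $X_2$. Together with Proposition \ref{p:bands}(c) and (d), this shows that the right hand side is bounded in $X_1$. We now use \eqref{shell} three times, recalling that $|F-F_{q'}|^2\ge F$ for $q'\neq q$ and noting that $||\xi|^2-F^2|\le2F(1+\varrho)^2$. This gives
$$[-\Delta\tau+2V_1\tau]+\sum_{q'\ne q}\gamma_{q'}[\cos(\xi_{q'}\cdot x)\tau]+[\Delta\tau+F^2\tau]\le\frac C{\varpi(F)F}.$$
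Consequently
\begin{equation}\label{lead}
\big[F^2\gamma_q^{-1}\tau+2\cos(\xi_q\cdot x)\tau\big]\le Cq^2/F,
\end{equation}
and the same holds for $\tau'$.

{\tt Step 4 (asymptotics).} By \eqref{What} and \eqref{lead}, up to an error $O(q^2/F)$ the number $I_q(y)$ equals
$$\frac1{(2\pi)^d}\int\big(\hat\tau(\xi_q-\xi)+\hat\tau(-\xi_q-\xi)\big)\big(\hat\tau'(\xi-\xi_q)+\hat\tau'(\xi+\xi_q)\big)w_q(|\xi|)e^{-iL\xi\cdot y}\,d\xi.$$
In the two mixed products one of the arguments has length at least $F$, so they contribute $O(F^{-2})$. In the other two we substitute $\xi=\pm\xi_q+\zeta$. We have $e^{iL\xi_q\cdot y}=1$, $L|y_q|F\in2\pi\Z$, $|w_q'|\le CL|y_q|$ on $\R$, and
$$0\le|\pm\xi_q+\zeta|-(F\pm\omega_q\cdot\zeta)\le|\zeta|^2/(2F).$$
It follows that
$$w_q(|\pm\xi_q+\zeta|)=e^{-(\omega_q\cdot\zeta)^2}\cos(Ly_q\cdot\zeta)+O\big(L|y_q|(1+|\zeta|)^2/F\big).$$
Since $\tau$ and $\tau'$ are bounded in $X_2$, we conclude that
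$$|I_q(y)-M_q(y-y_q)-M_q(y+y_q)|\le CLq^2/F\le CL^{-9}q^{-8}.$$
The lemma follows by taking the geometric mean of this bound and the bound of Step 2.
\end{proof}

\section{The effective interaction}\label{s:eff}

For a unit vector $\omega$ set
\begin{align*}
\theta^\ex(\omega)&\coloneqq\frac1{(2\pi)^d}\int|\widehat{\chi_0\chi_1}(\zeta)|^2e^{-(\omega\cdot\zeta)^2}d\zeta,\\
\theta^\dir(\omega)&\coloneqq\frac1{(2\pi)^d}\int\widehat{\chi_0^2}(-\zeta)\,\widehat{\chi_1^2}(\zeta)\,e^{-(\omega\cdot\zeta)^2}d\zeta.
\end{align*}
These functions are real and continuous. The ground state $\chi_0$ has no zeros, so $\theta^\ex\ge c$. Define a bounded even sequence by $\vartheta(0)\coloneqq0$ and $\vartheta(\pm y_q)\coloneqq\sigma\theta^\dir(\omega_q)/\theta^\ex(\omega_q)$. Fix also a real radial $W_0\in C_c^\infty(\R^d)$ with
\begin{equation}\label{W0}
\la\chi_0\otimes\chi_1,\,W_0(x_1-x_2)(1+\sigma\Sw)\,\chi_0\otimes\chi_1\ra=1.
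\end{equation}
A multiple of a cutoff function that equals $1$ on a large ball has this property.

Let $\mathcal J$ be the space of real even sequences on $\Z^d$ with the norm $|J|_3$. For $|J|_3\le1$ define
$$W^J\coloneqq t\,\Big[(u+J(0))W_0+\sigma\sum_{q\ge1}\frac{J(y_q)}{\theta^\ex(\omega_q)}W_q\Big].$$
This potential is real and radial. Since $t$ is exponentially small in $L$, \eqref{Wq} gives
\begin{equation}\label{WJ}
|\partial^\alpha W^J(x)|\le C_\alpha t^{3/4}e^{-2|x|/L},\qquad|W^J(x)-W^{J'}(x)|\le Ct^{3/4}e^{-2|x|/L}|J-J'|_3.
\end{equation}
In particular, $W^J$ obeys \eqref{Wbd}. Let $\Lambda^J$ be the kernel whose only nonzero entries are
$$(\Lambda^J)^\ex(y,0,0)\coloneqq J(y),\qquad(\Lambda^J)^\dir(y,0,0)\coloneqq\vartheta(y)J(y).$$

\begin{prop}[The kernel of $\mathcal T$]\label{p:eff}
Let $\beta\ge4$, let $b$ be real and even with $|b|_{4\beta+12}\le1$, and let $W=W^J$. For large $L$ we have $\|(1+RW)^{-1}\|_\beta\le2$ and
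$$t^{-1}K[\mathcal T]=U+\Lambda^J+\Xi^J,\qquad|\Xi^0|_\beta\le o(1),\qquad|\Xi^J-\Xi^{J'}|_\beta\le o(1)|J-J'|_3,$$
uniformly in $b$ and in $J,J'$ in the unit ball of $\mathcal J$.
\end{prop}

\begin{proof}
{\tt Step 1 (first order).} By Proposition \ref{p:bands}(b) and (d), the product $\varphi_j\varphi_{j',m}$ converges in $L^2$ to $\chi_j\chi_{j'}$ if $m=0$, and to zero otherwise. Hence, for fixed $(y,m,m')\ne0$, we have $M_q(y)\to0$. (If $m=m'=0$ this is the Riemann--Lebesgue lemma.) For $(y,m,m')=0$ the limit is $\theta^\dir(\omega_q)$ or $\theta^\ex(\omega_q)$, according to the choice of $(\tau,\tau')$. The convergence is uniform in $q$ because the unit sphere is compact. By \eqref{Mq} and dominated convergence, it holds in the norm $|\cdot|_\beta$.

We combine this with Lemma \ref{l:rad}, applied with $\beta+1$, and with the bound
$$\sum_ye^{3|y|-4(|y|-|y_q|)_+}\le Cq\,e^{3|y_q|}.$$
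The result is that $\sigma\theta^\ex(\omega_q)^{-1}K[W_q]$ differs from $\Lambda^{J_q}$, where $J_q$ is the indicator of $\{y_q,-y_q\}$, by a kernel of norm at most $o(1)e^{3|y_q|}$, uniformly in $q$.

The entries of $K[W_0]$ decay at every exponential rate in $(y,m,m')$, by Proposition \ref{p:bands}(b) and \eqref{pair}, and they tend to zero for $(y,m,m')\ne0$. Thus $|uK[W_0]-U|_\beta\to0$ by \eqref{W0}. Summing these estimates, we see that $t^{-1}K[W^J]-U-\Lambda^J$ obeys the bounds claimed for $\Xi^J$.

{\tt Step 2 (higher orders).} Let $\beta'\coloneqq2\beta+6$. Since $\|T_n\|_{\beta'}\le e^{2\beta'|n|}$, estimate \eqref{CT} and a Neumann series give $\|R\|_{\beta'}\le C$. By \eqref{WJ} we then have $\|(1+RW)^{-1}\|_{\beta'}\le2$, and $Z$ is bounded and Lipschitz in $J$ in the norm $\|\cdot\|_{\beta'}$. By \eqref{WJ} and Proposition \ref{p:bands}(b),
$$\|W\,\varphi_{j,l}\otimes\varphi_{j',l'}\|_{\beta',(l,l')}\le Ct^{3/4}e^{-2|l-l'|}.$$
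Hence, by \eqref{pair}, the entries of $t^{-1}K[WZW]$ are bounded by
$$Ct^{1/2}e^{-2|y|-2|y+m'-m|}e^{-\beta'(|m|+|m'|)/2}\le Ct^{1/2}e^{-4|y|}e^{-(\beta+1)(|m|+|m'|)}.$$
This kernel has norm $O(t^{1/2})$. Varying one of the three factors of $WZW$ at a time shows that its Lipschitz constant is $O(t^{1/2})$ as well. In view of \eqref{T}, the proof is complete.
\end{proof}

\section{Expansion of the resolvent}\label{s:exp}

Let $\mathcal O_\eta$ be the space of bounded, $2\pi\Z^d$-periodic holomorphic functions on $\{p\in\C^d:|\Im p|<\eta\}$, with the supremum norm. The following estimate is proved in Appendix \ref{s:appB}.

\begin{lem}[Bounds on the Green function]\label{l:green}
There are $\eta_0>0$, $\eps_0\in(0,\frac12)$ and $C_0\ge1$ such that, for all $r\in\mathcal O_{\eta_0}$ with $\|r\|<\eps_0$ and all $y,y'\in\Z^d$,
$$|G_r(y)G_r(y')|\le C_0|G_r(y+y')|,\qquad|G_r(y)|\ge C_0^{-1}e^{-C_0|y|}.$$
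\end{lem}

The next lemma makes precise the following idea. When the pair moves by $Y$, both particles have to travel from $0$ to $Y$, and each of them pays one Green function.

\begin{lem}[Expansion in squares of $G_r$]\label{l:exp}
Let $\beta\ge C_0+3$, $N\ge0$ and $\|r\|<\eps_0$. For every kernel $K$ with $|K|_\beta<\infty$ and every $k\in\R^d$,
$$\big((G_rK(k))^NG_r\one\big)(0)=\sum_{Y\in\Z^d}c^{(N)}_Y(r;K,\dots,K)\,e^{ik\cdot Y}G_r(-Y)^2.$$
The coefficients do not depend on $k$, are holomorphic in $r$ and $N$-linear in the kernels, and obey
$$\sum_Ye^{3|Y|}\sup_{\|r\|<\eps_0}|c_Y^{(N)}(r;K_1,\dots,K_N)|\le C^{N+1}\prod_{i=1}^N|K_i|_\beta.$$
Furthermore, $c^{(0)}(r)=G_r(0)^{-1}\one$, and $J\mapsto\mathcal LJ\coloneqq c^{(1)}(0;\Lambda^J)$ is an isomorphism of $\mathcal J$.
\end{lem}

\begin{proof}
We insert \eqref{Kk}. A term of the resulting sum is labelled by $N$ triples $(n_i,m_i,m_i')$, each of direct or exchange type, where $n_i$ is the variable $y$ in the $i$-th factor. Put
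$$(n_i',s_i)\coloneqq\begin{cases}(n_i+m_i'-m_i,\ m_i)&\text{for direct type},\\(m_i-m_i'-n_i,\ n_i+m_i')&\text{for exchange type}.\end{cases}$$
Let $n_0'=n_{N+1}=0$, $z_i\coloneqq n_i'-n_{i+1}$ and $Y\coloneqq\sum_is_i$. The term is the product of the $N$ kernel entries and $e^{ik\cdot Y}\prod_{i=0}^NG_r(z_i)$. We define $c_Y^{(N)}$ by summing the terms with a given $Y$ and dividing by $e^{ik\cdot Y}G_r(-Y)^2$.

To estimate a term, follow two labelled particles that start at $0$, one heavy and one light. The light one first moves by $-z_0$. Then, for $i=1,\dots,N$, the following happens. The heavy particle jumps by $m_i$ and the light one by $m_i'$. If the $i$-th triple is of exchange type, they swap roles. Finally the particle that is now light moves by $-z_i$. By induction, after the $i$-th round the heavy particle is at $s_1+\dots+s_i$ and the light one is displaced from it by $n_{i+1}$. So both particles end at $Y$.

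Consider one of the two particles. Let $I\subset\{0,\dots,N\}$ index its moves and let $n$ be the sum of its jumps. Then $\sum_{i\in I}z_i-n=-Y$, and Lemma \ref{l:green} gives
$$\prod_{i\in I}|G_r(z_i)|\le C_0^{|I|}\frac{|G_r(-Y)|}{|G_r(-n)|}\le C_0^{|I|+1}e^{C_0|n|}|G_r(-Y)|.$$
Every move and every jump belongs to exactly one particle. Therefore
$$\prod_{i=0}^N|G_r(z_i)|\le C_0^{N+3}e^{C_0\sum_i(|m_i|+|m_i'|)}|G_r(-Y)|^2.$$
Since $|Y|\le\sum_i(|n_i|+|m_i|+|m_i'|)$, the stated bound follows. The sums converge uniformly in $r$, so they are holomorphic.

The formula for $c^{(0)}$ is clear. Since $G_0$ is real and even,
$$\mathcal LJ=J+\Big(\sum_y\vartheta(y)\frac{G_0(y)^2}{G_0(0)^2}J(y)\Big)\one.$$
This is a bounded operator on $\mathcal J$. It obeys $(\mathcal L-1)^2=0$ because $\vartheta(0)=0$, so it is invertible.
\end{proof}

\section{A division lemma}\label{s:div}

When we substitute $r=r_k$ in Lemma \ref{l:exp}, the coefficients begin to depend on $k$. We remove this dependence without any loss of decay, by an iteration similar to the usual proof of the Weierstrass division theorem. Let $\eta_1\coloneqq2C_0+4$, and let $\mathcal X$ be the space of sequences $c=(c_Y)_{Y\in\Z^d}$ in $\mathcal O_{\eta_1}$ with norm $\sum_Ye^{3|Y|}\|c_Y\|$. Let $\mathcal X_0\subset\mathcal X$ consist of the sequences of constant functions.

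\begin{lem}[Division]\label{l:div}
Let $k\mapsto r_k\in\mathcal O_{\eta_0}$ be periodic and holomorphic for $|\Im k|<\eta_1$, with $\|r_k\|\le\delta$. For $c\in\mathcal X$ and $k\in\R^d$ set
$$\rho_Y(k)\coloneqq e^{ik\cdot Y}G_{r_k}(-Y)^2,\qquad(\mathcal Ec)(k)\coloneqq\sum_Yc_Y(k)\rho_Y(k).$$
If $\delta$ is small enough, there is a linear map $\mathcal R:\mathcal X\to\mathcal X_0$ that is the identity on $\mathcal X_0$ and obeys $\mathcal E\mathcal R=\mathcal E$ and $\|\mathcal R\|\le C$. The constant $C$ and the threshold for $\delta$ depend only on $d$, $C_0$ and $\eps_0$.
\end{lem}

\begin{proof}
Let $Q_{Y,n}(r)\coloneqq G_r(-Y)^2/G_r(-Y-n)^2$. By Lemma \ref{l:green}, this is a holomorphic function on the ball $\|r\|<\eps_0$, bounded by $C_0^4e^{2C_0|n|}$. The Schwarz lemma gives
$$|Q_{Y,n}(r_k)-Q_{Y,n}(0)|\le C\delta e^{2C_0|n|}\qquad\text{for }|\Im k|<\eta_1.$$
Expand $c_Y(k)=\sum_nc_{Y,n}e^{ik\cdot n}$, where $|c_{Y,n}|\le e^{-\eta_1|n|}\|c_Y\|$, and define
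\begin{align*}
(\mathcal Cc)_{Y'}&\coloneqq\sum_{Y+n=Y'}c_{Y,n}Q_{Y,n}(0),\\
(\mathcal Nc)_{Y'}(k)&\coloneqq\sum_{Y+n=Y'}c_{Y,n}\big(Q_{Y,n}(r_k)-Q_{Y,n}(0)\big).
\end{align*}
Since $\sum_ne^{(3+2C_0-\eta_1)|n|}<\infty$, the maps $\mathcal C:\mathcal X\to\mathcal X_0$ and $\mathcal N:\mathcal X\to\mathcal X$ have norms at most $C$ and $C\delta$. The identity $e^{ik\cdot n}\rho_Y(k)=Q_{Y,n}(r_k)\rho_{Y+n}(k)$ shows that $\mathcal E=\mathcal E\mathcal C+\mathcal E\mathcal N$. Hence $\mathcal R\coloneqq\mathcal C(1-\mathcal N)^{-1}$ obeys $\mathcal E\mathcal R=\mathcal E$. On $\mathcal X_0$ we have $\mathcal C=1$ and $\mathcal N=0$, because $Q_{Y,0}=1$.
\end{proof}

\section{The localized states}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:band}]
{\tt Step 1 (a scalar equation).} Fix $\beta\coloneqq\eta_0+\eta_1$, which exceeds $C_0+3$, and $\eta\coloneqq4\beta+12$. Let $\eps>0$ be small and $|b|_\eta\le\eps$. By Propositions \ref{p:bands} and \ref{p:eff} there is $L_0$, depending on $\eps$, such that for $L\ge L_0$ the numbers $|\alpha_0|_\beta$, $|\alpha_1-a|_\beta$, $|\Xi^0|_\beta$ and the Lipschitz constant of $\Xi^J$ are at most $\eps$. By \eqref{rk}, Lemma \ref{l:div} applies with $\delta=3\eps$. The constants below do not depend on $\eps$.

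We take $J$ in a small ball $|J|_3\le\varrho$ and set $K\coloneqq\Lambda^J+\Xi^J$, so that $|K|_\beta\le C(\eps+\varrho)$. The series
\begin{equation}\label{fk}
f_k\coloneqq\sum_{N\ge0}(G_{r_k}K(k))^NG_{r_k}\one
\end{equation}
converges in $\ell^2$ for real $k$ and solves $(D+r_k)f_k=\one+K(k)f_k$. Thus $f_k$ solves \eqref{fibre} with the full kernel $U+K$ if and only if
\begin{equation}\label{scalar}
\Theta(k)\coloneqq f_k(0)-G_0(0)=0.
\end{equation}

{\tt Step 2 (symmetries).} For real $k$ the symbol $D+r_k$ is real, and $r_{-k}(-p)=r_k(p)$. Hence $G_{r_{-k}}(y)=G_{r_k}(-y)=\overline{G_{r_k}(y)}$, and
\begin{equation}\label{sym}
\rho_Y(-k)=\rho_{-Y}(k)=\overline{\rho_Y(k)}.
\end{equation}
The operator $\mathcal T$ is self-adjoint and commutes with $\Sw$, so $K(k)$ is self-adjoint and $\Theta(k)$ is real. The kernel $K$ is real, so $\Theta(-k)=\overline{\Theta(k)}=\Theta(k)$. Define $\mathcal P:\mathcal X_0\to\mathcal J$ by $(\mathcal Pc)_Y\coloneqq\frac12\Re(c_Y+c_{-Y})$. If $\Theta=\mathcal Ec$ with $c\in\mathcal X_0$, then averaging $\Theta(k)$, $\Theta(-k)$ and their complex conjugates and using \eqref{sym} gives $\Theta=\mathcal E\mathcal Pc$.

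{\tt Step 3 (choice of $J$).} By Lemma \ref{l:exp} we have $\Theta=\mathcal Ec^J$, where $c^J\in\mathcal X$ is given by
$$c^J(k)\coloneqq\frac{G_{r_k}(0)-G_0(0)}{G_{r_k}(0)^2}\,\one+\sum_{N\ge1}c^{(N)}(r_k;K,\dots,K).$$
Write $c^J=\mathcal LJ+\mathcal M(J)$. The remainder consists of four parts. The multiple of $\one$ does not depend on $J$ and has norm $O(\eps)$. The difference $c^{(1)}(r_k;\Lambda^J)-c^{(1)}(0;\Lambda^J)$ is linear in $J$ with norm $O(\eps)$, by the Schwarz lemma. The term $c^{(1)}(r_k;\Xi^J)$ has norm and Lipschitz constant $O(\eps)$. The terms with $N\ge2$ have total norm $O(|K|_\beta^2)$ and Lipschitz constant $O(\eps+\varrho)$. Therefore
$$\|\mathcal M(0)\|_{\mathcal X}\le C\eps,\qquad\|\mathcal M(J)-\mathcal M(J')\|_{\mathcal X}\le C(\eps+\varrho)|J-J'|_3.$$
By Lemma \ref{l:div} and Step 2,
$$\Theta=\mathcal E\mathcal P\mathcal Rc^J=\mathcal E\big(\mathcal LJ+\mathcal P\mathcal R\mathcal M(J)\big).$$
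Choose first $\varrho$ and then $\eps$ small. Then $J\mapsto-\mathcal L^{-1}\mathcal P\mathcal R\mathcal M(J)$ is a contraction of the ball $|J|_3\le\varrho$ of $\mathcal J$. At its fixed point, \eqref{scalar} holds for all real $k$. We set $W\coloneqq W^J$.

{\tt Step 4 (the wave function).} Fix a small $\eta'>0$ such that $|D(p)|\ge\frac12$ for $|\Im p|\le2\eta'$. For $|\Im k|<\eta'$, the operators $G_{r_k}$ and $K(k)$ have norms at most $C$ and $C|K|_\beta$ with respect to $|\cdot|_{\eta'}$. If $\varrho$ and $\eps$ were chosen small enough, \eqref{fk} therefore converges in this norm to a periodic holomorphic function of $k$. Hence
$$\psi(l,l')\coloneqq\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}e^{ik\cdot l}f_k(l'-l)\,dk$$
decays exponentially on $\Z^{2d}$, and it solves \eqref{latt}. As explained in \S\ref{s:idea}, it gives a solution $\Psi=(1+RW)^{-1}\Psi^\flat$ of \eqref{main} with $\Sw\Psi=\sigma\Psi$. By Proposition \ref{p:bands}(b), Proposition \ref{p:eff} and \eqref{pair}, we have $\|\Psi\|_{\beta'',0}<\infty$ for some $\beta''>0$. Elliptic regularity shows that $\Psi$ is smooth and decays exponentially together with its derivatives.

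The series $\Psi_k$ thus converges, decays exponentially in $x_1-x_2$, and obeys $T_n\Psi_k=e^{ik\cdot n}\Psi_k$ and $H\Psi_k=(\lambda+t\hat b(k))\Psi_k$. Finally, $\Pi\Psi=\Psi^\flat$ and \eqref{scalar} give
\begin{equation}\label{dual}
\la\Phi_{0,0},T_n\Psi\ra=\psi(n,n)=G_0(0)\one(n).
\end{equation}
So $\la\Phi_{0,0},\Psi_k\ra=G_0(0)\ne0$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loc}]
Take $b=0$ in Theorem \ref{t:band}. All the translates $T_n\Psi$ are eigenfunctions with eigenvalue $\lambda$, and they are linearly independent by \eqref{dual}.
\end{proof}

\appendix

\section{The two lowest bands: proofs}\label{s:appA}

\begin{proof}[Proof of Proposition \ref{p:bands}]
{\tt Step 1 (proof of (a)).} Up to an error $\|V_1\|_\infty$, each Floquet eigenvalue of $h$ lies between the corresponding Neumann and Dirichlet eigenvalues of $-\Delta+v$ on $[-L/2,L/2]^d$. By the min-max principle and a smooth partition of unity at scale $L$, these converge to the min-max values of $-\Delta+v$ on $\R^d$. The first two values are $E_0$ and $E_1$, and the third is larger. This proves (a), and shows that the Floquet fibres of $P_0$ and $P_1$ have rank one.

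{\tt Step 2 (one well).} Fix $j$ and write $\mu=\mu_j$. By regular perturbation theory, $-\Delta+v+V_1$ has a real normalized eigenfunction $\chi$ with eigenvalue $E_j^L$ such that $E_j^L-E_j$ and $\|\chi-\chi_j\|_{L^2}$ are $O(L^{-\infty})$. Let $\mathcal Y$ be the space with norm $\|e^{(\mu-1/L)|x|}f\|_{L^2}$. By Young's inequality, $\mathcal G\coloneqq(-\Delta+\mu^2)^{-1}$ has norm at most $L^C$ on $\mathcal Y$. In particular $\chi_j=-\mathcal Gv\chi_j$ has norm at most $L^C$ there. With $V_2\coloneqq V_1+E_j-E_j^L$ we have
$$(1+\mathcal GV_2)(\chi-\chi_j)=-\mathcal G\big(v(\chi-\chi_j)+V_2\chi_j\big).$$
The Neumann series for $(1+\mathcal GV_2)^{-1}$ converges on $L^2$ and on $\mathcal Y$. Since $v$ has compact support,
\begin{equation}\label{Y}
\|\chi-\chi_j\|_{\mathcal Y}=O(L^{-\infty}),\qquad\|\chi\|_{\mathcal Y}\le L^C.
\end{equation}

{\tt Step 3 (proof of (b)).} A superscript $n$ will denote translation by $Ln$. Set
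$$\kappa\coloneqq(h-E_j^L)\chi=\sum_{m\ne0}v^m\chi,\qquad B\coloneqq(h-E_j^L)^{-1}(1-P_j),\qquad f\coloneqq P_j\chi=\chi-B\kappa.$$
For every $\beta$ we have $\|\kappa\|_{\beta,0}\le L^Ce^{-\mu L}$ by \eqref{Y}, and $\|B\|_\beta\le C$ by \eqref{CT}. Hence $\|f-\chi_j\|_{\beta,0}\to0$ by \eqref{pair}. The real even sequence $S(n)\coloneqq\la f^n,f\ra$ converges pointwise to $\one$ and is bounded by $Ce^{-(\beta+1)|n|}$, so $|S-\one|_\beta\to0$. Define the convolution power $S^{-1/2}$ by the binomial series, and set
$$\varphi_j\coloneqq\sum_nS^{-1/2}(n)f^n.$$
Then $\|\varphi_j-\chi_j\|_{\beta,0}\to0$, and the translates of $\varphi_j$ are orthonormal. They span the range of $P_j$ because its fibres have dimension one.

{\tt Step 4 (proof of (c)).} The expansion in (c) holds with $t\alpha_j=S^{-1}*M$, where
$$M(n)\coloneqq\la f^n,(h-E_j^L)f\ra=\sum_{m\ne0}\int v^m\chi^n\chi\,dx-\la B\kappa^n,\kappa\ra.$$
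This sequence is real and even. By \eqref{pair}, the last term has norm $O(L^Ce^{-2\mu L})$ with respect to $|\cdot|_\beta$. By \eqref{Y}, the $m$-th integral is at most $L^Ce^{-(\mu L-1)(|m|+|m-n|)}$. For $j=0$ it follows that $|M|_\beta\le L^Ce^{-\mu_0L}=o(t)$.

Let $j=1$. We have $|m|+|m-n|\ge\sqrt2$ unless $m=n=\omega$ with $\omega=\pm e_i$, so all the other integrals together contribute $o(t)$. For $m=n=\omega$, estimate \eqref{Y} and the identity $\chi_1=-g*(v\chi_1)$ show that the integral equals
$$-\iint(v\chi_1)(x)\,g(x-x'+L\omega)\,(v\chi_1)(x')\,dx\,dx'+o(t).$$
Since $g(x+L\omega)/t\to e^{-\mu_1\omega\cdot x}$ locally uniformly, this is $-tA(\omega)A(-\omega)+o(t)$. Hence $|\alpha_1-a|_\beta\to0$.

{\tt Step 5 (proof of (d)).} By (b) and (c), the function $\phi\coloneqq e^{\nu\cdot x}\varphi_j$ is bounded in $L^2$ and solves
$$-(\nabla-\nu)^2\phi=(E_j^L-V)\phi+t\sum_n\alpha_j(n)e^{L\nu\cdot n}\phi^n.$$
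For $N\ge1$, the weight $w(\xi)\coloneqq\min\{\varpi(|\xi|),N\}$ is submultiplicative. By \eqref{vhat} and the choice of $\gamma_q$, the Fourier coefficients of $V$ are summable with the weight $\varpi$, uniformly in $L$. The equation therefore gives
$$\|(1+|\xi|)^2w\hat\phi\|_{L^2}\le C\|w\hat\phi\|_{L^2},$$
with $C$ independent of $N$. On the right hand side, the region $(1+|\xi|)^2\ge2C$ can be absorbed into the left hand side, and the rest is controlled by $\|\phi\|_{L^2}$. Letting $N\to\infty$ proves the first bound in (d). For the second one write
$$e^{\nu\cdot x}\varphi_j\varphi_{j',m}=e^{-L\nu'\cdot m}\,\big(e^{(\nu+\nu')\cdot x}\varphi_j\big)\big(e^{-\nu'\cdot(x-Lm)}\varphi_{j',m}\big),$$
with $|\nu'|=\beta/L$ and $L\nu'\cdot m=\beta|m|$, and use that $X_2$ is a translation invariant algebra.
\end{proof}

\section{Bounds on the Green function: proofs}\label{s:appB}

For $r=0$ the estimate below is the classical asymptotic behaviour of the Green function of a random walk (compare \cite{NS}). We need it for complex $r$, where positivity is not available.

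\begin{proof}[Proof of Lemma \ref{l:green}]
Replacing $p_i$ by $p_i+\pi$ changes the sign of $a_i$ and does not affect $|G_r|$, so we may assume that all $a_i$ are positive. We prove that, uniformly for $\|r\|<\eps_0$,
\begin{equation}\label{OZ}
|G_r(y)|\asymp(1+|y|)^{-(d-1)/2}e^{-N_r(y)},
\end{equation}
where $N_r$ is convex and positively homogeneous on $\R^d$, with $0\le N_r(y)\le C|y|$. This implies the lemma, because $N_r$ is subadditive and $1+|y+y'|\le(1+|y|)(1+|y'|)$.

{\tt Step 1 (the free phase).} Up to permutations and reflections of the coordinates, it suffices to consider $y=y_1(1,s)$ with $y_1>0$ and $s\in[-2,2]^{d-1}$. In this proof $y_1$ is the first coordinate of $y$, and we write $p=(p_1,p')$. For $d=1$ the variables $s$ and $p'$ are absent, and only the residue calculation below is needed.

The surface $2\sum_ia_i\cosh\xi_i=z$ is compact, encloses the origin and has positive curvature. Let $(\xi_1,\xi')$ be the point, depending on $s$, where its outer normal has the direction $(1,s)$. Then $\xi_1\ge c$. Near this point the surface is a graph $\xi_1=\Gamma(\xi')$, where $\nabla\Gamma=-s$ at the point and $\Gamma''$ is negative definite.

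Let $p'=\theta+i\xi'$ with $\theta\in[-\pi,\pi]^{d-1}$. A root $\zeta$ of $D(\zeta,p')=0$ obeys
$$2a_1\cosh(\Im\zeta)\ge2a_1\Re\cos\zeta=z-2\sum_{i\ge2}a_i\cosh\xi_i\cos\theta_i\ge2a_1\cosh\xi_1+c|\theta|^2.$$
Hence, modulo $2\pi$, there is exactly one root $\zeta_0(p')$ in the closed upper half-plane. It is simple, and $\Im\zeta_0\ge\xi_1+c|\theta|^2$. For small $\theta$ we have $\zeta_0=i\Gamma(\xi'-i\theta)$. Thus $\phi_0(p')\coloneqq-i(\zeta_0(p')+s\cdot p')$ has a nondegenerate critical point at $p'=i\xi'$, with Hessian $-\Gamma''$.

{\tt Step 2 (the perturbed phase).} Let $\kappa\coloneqq2+\max_{s,\theta}\Im\zeta_0$ and $\eta_0\coloneqq\kappa+2+\max_s|\xi'|$. Let $\eps_0$ be small. For $p'$ in a fixed complex neighbourhood of the tori of Step 1, Rouch\'e's theorem shows that $D+r$ has exactly one zero $\zeta_r(p')$ with $0\le\Im p_1\le\kappa$, modulo $2\pi$. It is simple, holomorphic in $p'$, and $O(\eps_0)$-close to $\zeta_0$.

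By Cauchy's estimates and the implicit function theorem, $\phi_r\coloneqq-i(\zeta_r+s\cdot p')$ has a nondegenerate critical point $p_r'(s)=i\xi'+O(\eps_0)$, and
\begin{equation}\label{saddle}
\Re\big(\phi_r(p_r'+\theta)-\phi_r(p_r')\big)\ge c|\theta|^2\qquad\text{for }\theta\in[-\pi,\pi]^{d-1}.
\end{equation}
Moreover, $n_r(s)\coloneqq\Re\phi_r(p_r'(s))$ is $O(\eps_0)$-close to $n_0$ in the $C^2$ norm. The function $n_0(s)=\Gamma(\xi')+s\cdot\xi'$ is positive and has Hessian $(-\Gamma'')^{-1}$. Hence $n_r$ is positive and convex.

{\tt Step 3 (asymptotics).} In the integral for $G_r(y)$ we first move $p'$ to the torus through $p_r'(s)$. No pole is met, because $\Re D\ge2a_1(\cosh\xi_1-1)-O(\eps_0)$ for real $p_1$ along the way. We then move $p_1$ to $\Im p_1=\kappa$ and obtain
$$G_r(y)=\frac i{(2\pi)^{d-1}}\int\frac{e^{-y_1\phi_r(p')}}{\partial_{p_1}(D+r)(\zeta_r(p'),p')}\,dp'+O\big(e^{-y_1(n_r(s)+1)}\big).$$
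The amplitude is smooth, and its modulus is bounded above and below. By \eqref{saddle} and the method of stationary phase \cite[Theorem 7.7.5]{Ho}, the integral has modulus comparable to $y_1^{-(d-1)/2}e^{-y_1n_r(s)}$ for $y_1\ge C$, uniformly in $s$ and $r$. This is \eqref{OZ} for large $|y|$, with $N_r(y)\coloneqq y_1n_r(s)$. For the finitely many remaining $y$, expanding $1/D$ in a geometric series shows that $G_0(y)>0$. So \eqref{OZ} holds for them too, after decreasing $\eps_0$.

{\tt Step 4 (convexity).} The interiors of the $2d$ cones considered above cover $\R^d\setminus\{0\}$. On each of them $N_r$ is convex, because $n_r$ is. The definitions agree on overlaps, since they are continuous and homogeneous and equal $-\lim_{j\to\infty}j^{-1}\log|G_r(jy)|$ for $y\in\Z^d$. Thus $N_r$ is convex on every line that misses the origin. On lines through the origin it is convex because it is nonnegative and positively homogeneous.
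\end{proof}

\end{document}
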